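\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\newcommand{\e}{\varepsilon}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\allowdisplaybreaks

\title{\bf On the metric theory of the inequality $\|n_kx\|\le\psi(k)$\footnote{{\it 2020
Mathematics Subject Classification.} 11J83, 11K60, 11N25.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how small $\|n_kx\|$ must become, for almost all $x$, when $(n_k)$ is an arbitrary
increasing sequence of integers. This problem has long been attacked through GCD sums. Recently
Hauke-Treuer and Munsch proved that $\|n_kx\|\le k^{-1}(\log\log k)^{-2}$ infinitely often, and left
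open whether $(\log\log k)^{-2}$ can be replaced by a negative power of $\log k$. We show that it
cannot, and we find the true rate up to a power of the loglog: the inequality
$\|n_kx\|\le k^{-1}\exp(-2\sqrt{\log\log k})(\log\log k)^\gamma$ has infinitely many solutions a.e.\
for every $(n_k)$ if $\gamma\ge 8$, but not if $\gamma<-3$. With the same precision we determine the
least possible average proportion of new fractions with denominator $n_k$, a quantity introduced by
Cassels.
\end{abstract}

\section{Introduction}

Let $n_1<n_2<\dots$ be positive integers, let $\psi$ be a nonnegative, non-increasing function on
$\mathbb N$, and consider the inequality
\begin{equation}\label{main}
\|n_kx\|\le\psi(k),
\end{equation}
where $\|\cdot\|$ is the distance from the nearest integer. Call $\psi$ {\it universal} if, for every
increasing sequence $(n_k)$, (\ref{main}) has infinitely many solutions for almost all $x$. For
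$n_k=k$, Khintchine's theorem says that the divergence of $\sum\psi(k)$ is all that is needed. For
general $(n_k)$ one and the same fraction can be written with many of the denominators $n_k$, and it
is an old problem how much this costs; see \cite[Chapter 3]{ha} and \cite[Section 1.4]{hm} for its
history. Through the GCD sum estimate of Dyer and Harman \cite{dh}, the function
$k^{-1}\exp(C\log k/\log\log k)$ is universal. The sharper estimates of Aistleitner, Berkes and Seip
\cite{abs}, Bondarenko and Seip \cite{bs} and de la Bret\`eche and Tenenbaum \cite{bt} reduce the
exponent to $C(\log k\log\log\log k/\log\log k)^{1/2}$. The method of Aistleitner, El-Baz and Munsch
\cite{aem} gives $\psi(k)=1/k$. This was pointed out by Hauke-Treuer and Munsch \cite{hm}, who also
showed that $1/k$ is optimal if the $n_k$ are merely distinct. For increasing sequences they proved
that
$$\psi(k)=\frac{1}{k(\log\log k)^2}$$
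is universal, which is the best result to date. They showed that their method cannot reach
$k^{-1}(\log k)^{-\e}$ for any $\e>0$, and left open whether such a function is universal. We will
see that the answer is negative and that the threshold lies well between these two rates. Put
$$w(k)=\frac{\exp(2\sqrt{\log\log k})}{\log k}\qquad(k\ge3).$$

\medskip\noindent
{\bf Theorem 1.} {\it If $\psi$ is nonnegative, non-increasing and
\begin{equation}\label{div}
\sum_{k=3}^\infty\psi(k)\,w(k)\,(\log\log k)^{-9}=\infty,
\end{equation}
then $\psi$ is universal. Conversely, there is an increasing sequence $(n_k)$ of positive integers
such that (\ref{main}) has a.e.\ only finitely many solutions whenever $\psi$ is nonnegative,
non-increasing and
\begin{equation}\label{conv}
\sum_{k=3}^\infty\psi(k)\,w(k)\,(\log\log k)^{2}<\infty.
\end{equation}}

In particular, a function given for large $k$ by
$$\psi(k)=\frac{(\log\log k)^\gamma}{k\exp(2\sqrt{\log\log k})}$$
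is universal for $\gamma\ge8$ and is not universal for $\gamma<-3$. Thus both the order
$\sqrt{\log\log k}$ and the constant $2$ are exact. The critical value of $\gamma$ remains
undetermined.

The same argument answers an extremal question about fractions. Let $\nu_k$ be the proportion of the
fractions $c/n_k$, $0\le c<n_k$, which cannot be written with any of the denominators
$n_1,\dots,n_{k-1}$. Cassels \cite{ca} extended Khintchine's theorem to sequences for which the
averages $N^{-1}\sum_{k\le N}\nu_k$ stay away from $0$, a property not shared by all sequences. The
next theorem shows how small these averages can be.

\bigskip\noindent
{\bf Theorem 2.} {\it For every increasing sequence $(n_k)$ of positive integers and all $N\ge3$ we
have
\begin{equation}\label{t2a}
\frac1N\sum_{k=1}^N\nu_k\gg w(N)(\log\log N)^{-9}
\end{equation}
with an absolute implied constant. For the sequence in the second part of Theorem 1 we have
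\begin{equation}\label{t2b}
\frac1N\sum_{k=1}^N\nu_k\ll w(N)(\log\log N)^{2},
\end{equation}
and for every $\e>0$ and almost all $x$
\begin{equation}\label{t2c}
\min_{k\le N}\|n_kx\|>\frac{(\log N)^{1-\e}}{N}\qquad\text{for infinitely many }N.
\end{equation}}

Relation (\ref{t2c}) concerns uniform approximation. It is proved in \cite{hm} that for any $(n_k)$
and almost all $x$ the minimum in (\ref{t2c}) is eventually at most $(\log N)^{2+\e}/N$, and the
possibility is raised there that $(\log N)^\e/N$ might do. By Theorem 2 the optimal exponent lies
between $1$ and $2$.

Two steps of the proof parallel those of Berkes \cite{be}, who studied the a.e.\ convergence of
$\sum c_kf(n_kx)$. His positive result comes from a GCD sum estimate which is uniform in an auxiliary
exponent, so that this exponent can be made to depend on $N$. His negative result comes from stringing
together dilated copies of extremal finite sets. Our uniform estimate is Lemma 2, and we choose its
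exponent separately for each range of primes. A further step is Lemma 3. There the GCD sum is
used to bound a conditional entropy instead of a second moment, and this allows us to replace an
arbitrary set of denominators by an explicit random integer.

Several other ingredients have earlier sources. Lemma 1 is a variant of the sieve of \cite{aem}, and
the use of Catlin's conjecture follows \cite{hm}. Lemma 2 is proved by tensorizing a one-dimensional
inequality, as in the theory of hypercontractivity \cite{bec}; the concentration of a $p$-adic
valuation on one value, which drives it, is familiar from \cite{km} and \cite{gw}. Adding independent
noise and selecting a small entropy increment are devices found in \cite{kv} and \cite{ta}. Our
extremal sets combine the example of Duffin and Schaeffer \cite{ds} with the clustering of divisors
behind Erd\H os' multiplication table problem (see \cite{fo}).

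\section{Proofs}

Throughout, $p$ denotes a prime, $v_p$ the $p$-adic valuation and $\varphi$ Euler's function. All
implied constants are absolute, $N$ is sufficiently large and $L=\log\log N$. For
$0\le i\le L-\log L$ let
$$\cP_i=\{p:\ e^{L-i-1}<\log p\le e^{L-i}\},$$
and write $i(p)=i$ for $p\in\cP_i$. These primes are at most $N$. Mertens' formula
$\sum_{p\le y}1/p=\log\log y+\text{const}+O(1/\log y)$ gives
\begin{equation}\label{mert}
\mu_i:=\sum_{p\in\cP_i}\frac1p=1+O(e^{i-L}).
\end{equation}
We use the following theorem of Koukoulopoulos and Maynard \cite[Theorem 2]{km}, formerly Catlin's
conjecture: if $\Psi:\mathbb N\to[0,\infty)$ satisfies
\begin{equation}\label{catlin}
\sum_{q=1}^\infty\varphi(q)\sup_{n:\ q\mid n}\frac{\Psi(n)}{n}=\infty,
\end{equation}
then for almost all $x$ we have $\|nx\|\le\Psi(n)$ for infinitely many $n$. For the basic properties
of Shannon entropy and for Pinsker's inequality we refer to \cite{ct}.

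For a finite set $A$ of positive integers put
\begin{equation}\label{V}
V(A)=\sum_{r\in\mathbb Q/\mathbb Z}\max\{1/a:\ a\in A,\ ar=0\},
\end{equation}
where $\max\emptyset=0$. Clearly $V$ is monotone and subadditive, and
$V(\{n_1,\dots,n_N\})=\nu_1+\dots+\nu_N$. Since multiplication by a positive integer $M$ is an
$M$-to-one map of $\mathbb Q/\mathbb Z$ onto itself, $V(MA)=V(A)$. If $\|ax\|\le\eta$, then $x$ is
within $\eta/a$ of some $r$ with $ar=0$. Hence
\begin{equation}\label{meas}
\text{meas}\Big\{x\in[0,1]:\ \min_{a\in A}\|ax\|\le\eta\Big\}\le2\eta V(A).
\end{equation}

We begin with three lemmas.

\bigskip\noindent
{\bf Lemma 1.} {\it Let $|A|=N$ and let $\cT$ be a set of squarefree integers whose prime factors are
at most $N$. For a rational number $h$ in $\mathcal H=\{a/g: a\in A,\ g\in\cT\}$, let $g(h)$ be the
least $g\in\cT$ with $gh\in A$. Then
$$V(A)\gg\frac1{\log N}\sum_{h\in\mathcal H}\frac1{g(h)}.$$}

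\noindent{\bf Proof.} Let $Q=\prod_{p\le2N}p$. Replacing $A$ by $Q^2A$, we may assume that every
$h\in\mathcal H$ is an integer divisible by $Q$. Write $h=h_1h_2$, where $h_1$ is composed of primes
$\le2N$ and $h_2$ of primes $>2N$. Let $\cX_h$ be the set of $r\in\mathbb Q/\mathbb Z$ whose reduced
denominator divides $h$ and is divisible by $h_1$. Then $|\cX_h|=h\varphi(Q)/Q$, and each $r\in\cX_h$
contributes at least $1/(hg(h))$ to (\ref{V}).

Let $h'\in\mathcal H$, $h'<h$. The sets $\cX_h$ and $\cX_{h'}$ are disjoint unless $h_1'=h_1$. In that
case $h_2'<h_2$ and
$$|\cX_h\cap\cX_{h'}|=|\cX_h|\,\frac{(h_2,h_2')}{h_2}\le\frac{|\cX_h|}{2N}.$$
There are at most $N$ such $h'$, because $h_2'$ is the part of some element of $A$ composed of primes
$>2N$. So the pairwise disjoint sets $\cX_h\setminus\bigcup_{h'<h}\cX_{h'}$ have at least $|\cX_h|/2$
elements. As $\varphi(Q)/Q\gg1/\log N$, the lemma follows.

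\bigskip\noindent
{\bf Lemma 2.} {\it There is an absolute constant $p_0$ with the following property. Let $0<\e\le1$,
let $\cQ$ be a finite set of primes satisfying $p\ge p_0$ and $p^\e\ge4$, and let
$0<\lambda_p\le p^{-3/4}$ for $p\in\cQ$. If $P$ is a probability distribution on at most $N$ positive
rationals composed of primes in $\cQ$, then
\begin{equation}\label{gcd}
\sum_{a,b}\sqrt{P(a)P(b)}\prod_{p\in\cQ}\lambda_p^{|v_p(a/b)|/2}
\le N^\e\exp\Big(32\sum_{p\in\cQ}\lambda_pp^{-\e/2}\Big).
\end{equation}}

For $\lambda_p=p^{-2\alpha}$ and integers $a,b$, the product on the left is the usual GCD kernel
$(a,b)^{2\alpha}/(ab)^\alpha$.

\medskip\noindent
{\bf Proof.} Put $\rho=2/(1+\e)$. Fix $p\in\cQ$ and write $\lambda=\lambda_p$. We first show that for
finitely supported $f,g\ge0$ on $\mathbb Z$
\begin{equation}\label{local}
\sum_{x,y}f(x)g(y)\lambda^{|x-y|/2}\le(1+32\lambda p^{-\e/2})\|f\|_{\ell^\rho}\|g\|_{\ell^\rho}.
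\end{equation}
The kernel is positive definite, so we may assume $f=g=F^{(1+\e)/2}$, where $F$ is a probability
distribution. Let $F$ be maximal at $x_0$ and put $q=1-F(x_0)$. For $d\ge1$ the Cauchy--Schwarz
inequality gives
$$\sum_xf(x)f(x+d)\le f(x_0+d)+\Big(\sum_{x\ne x_0}\sqrt{F(x)F(x+d)}\Big)^{1+\e}\le2q^{(1+\e)/2}.$$
Since $\lambda\le1/4$, the terms of (\ref{local}) with $x\ne y$ contribute at most
$8\sqrt{\lambda q^{1+\e}}$.

If $q\le p^{-1/2}$, then $q^\e\le p^{-\e/2}\le1/2$. The diagonal terms contribute at most
$1-q+q^{1+\e}\le1-q/2$, and
$$8\sqrt{\lambda q^{1+\e}}\le8\sqrt{q\lambda p^{-\e/2}}\le q/2+32\lambda p^{-\e/2}.$$
If $q>p^{-1/2}$, the diagonal terms contribute at most $(1-q)^\e\le1-\e q$, and
$$8\sqrt{\lambda q^{1+\e}}\le8p^{-1/8}q\le\e q,$$
because $\e\ge\log4/\log p$ and $p\ge p_0$. This proves (\ref{local}).

Now regard $\sqrt P$ as a function on $\mathbb Z^{\cQ}$ and apply (\ref{local}) in one coordinate
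after another, each time replacing the functions by their $\ell^\rho$ norms in that coordinate. The
left side of (\ref{gcd}) is then seen to be at most
$\|\sqrt P\|_{\ell^\rho}^2\prod_p(1+32\lambda_pp^{-\e/2})$. By H\"older's inequality
$\|\sqrt P\|_{\ell^\rho}^2\le N^\e$, and (\ref{gcd}) follows.

\bigskip
By a {\it Poisson integer} with parameters $(\lambda_p)$ we mean a finite product $\prod p^{\xi_p}$
in which the $\xi_p$ are independent Poisson variables with means $\lambda_p\ge0$. When independent
Poisson integers are multiplied, their parameters add. Put
\begin{equation}\label{par}
J=\lceil\sqrt L\log L\rceil,\qquad\cP=\cP_0\cup\dots\cup\cP_J,\qquad R_i=\lceil e^iL^5\rceil.
\end{equation}
The next lemma says that, whatever $X$ may be, $XG$ reveals essentially as much about $G$ as $GZ$
does, where $Z$ is a Poisson integer with controlled parameters.

\bigskip\noindent
{\bf Lemma 3.} {\it Let $G$ be a Poisson integer with parameters $0<\theta_p\le1/p$ $(p\in\cP)$, and
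let $X$ be a positive rational random variable, independent of $G$, taking at most $N$ values. Then
there are a Poisson integer $Z$ with parameters at most $R_{i(p)}/p$ $(p\in\cP)$, a random variable
$U$, and a function $W$ of $(XG,Z,U)$, such that $X,G,Z,U$ are independent and the distributions of
$(G,W)$ and $(G,GZ)$ have total variation distance $O(L^{-2})$.}

\medskip\noindent
{\bf Proof.} For a vector $m=(m_0,\dots,m_J)$ of nonnegative integers, let $Z_m$ be a Poisson integer
with parameters $m_{i(p)}\theta_p$, independent of $(X,G)$, and define the conditional entropy
$$\Phi(m)=H(X\mid XZ_m).$$
Suppose that $m$ and $m'$ differ only in the $i$-th coordinate, with $m_i=0$ and $m_i'=R_i$. We claim
that
\begin{equation}\label{step}
\Phi(m')-\Phi(m)\le C R_iL^{-5}\log L
\end{equation}
with an absolute constant $C$. We may write $Z_{m'}=Z_mZ^*$, where $Z^*$ is independent of $(X,Z_m)$
and has parameters $\lambda_p=R_i\theta_p$, $p\in\cP_i$. Let $X^*$ be the part of $X$ composed of
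primes in $\cP_i$. The corresponding parts of $XZ_m$ and $XZ_mZ^*$ are $X^*$ and $X^*Z^*$. Therefore
the pairs $(XZ_mZ^*,X^*)$ and $(XZ_m,Z^*)$ determine each other, and
\begin{equation}\label{chain}
\Phi(m')\le H(X^*\mid XZ_mZ^*)+H(X\mid XZ_m,Z^*)\le H(X^*\mid X^*Z^*)+\Phi(m).
\end{equation}

Every probability vector $(\pi_a)$ has entropy at most $2\log\sum_a\sqrt{\pi_a}$, by Jensen's
inequality. We apply this to the conditional distributions of $X^*$ and use Jensen's inequality once
more. If $P$ is the distribution of $X^*$, we get
\begin{align*}
\exp H(X^*\mid X^*Z^*)&\le\sum_y\Big(\sum_a\sqrt{P(a)\PP(Z^*=y/a)}\Big)^2\\
&=\sum_{a,b}\sqrt{P(a)P(b)}\sum_y\sqrt{\PP(Z^*=y/a)\PP(Z^*=y/b)}.
\end{align*}
The inner sum factors over $p\in\cP_i$. With $d=|v_p(a/b)|$, the factor belonging to $p$ is
$$\sum_{j\ge0}\frac{e^{-\lambda_p}\lambda_p^{j+d/2}}{\sqrt{j!\,(j+d)!}}\le\lambda_p^{d/2}.$$
We have thus arrived at the GCD sum (\ref{gcd}) with $\cQ=\cP_i$. Choose
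$$\e=10e^{i+1-L}\log L.$$
Then $\e\le1$ and $p^{-\e/2}\le L^{-5}$ for $p\in\cP_i$. Also $\lambda_p\le p^{-3/4}$, since
$R_i\le\log N$ and $p\ge\exp(\sqrt{\log N})$. Lemma 2 and (\ref{mert}) give
$$H(X^*\mid X^*Z^*)\le10e^{i+1}\log L+64R_iL^{-5}.$$
Together with (\ref{chain}) this proves (\ref{step}).

Now choose the $m_i$ independently and uniformly from $\{0,\dots,R_i-1\}$, and pass from $m$ to
$m+{\bf1}=(m_0+1,\dots,m_J+1)$ by raising one coordinate at a time. When the increment of $\Phi$ in
the $i$-th step is averaged over $m_i$, the sum telescopes. By (\ref{step}), this average is at most
$CL^{-5}\log L$, whatever the other coordinates are. Hence there is an $m$ with $m_i<R_i$ for all $i$
and
$$\Phi(m+{\bf1})-\Phi(m)\le C(J+1)L^{-5}\log L\ll L^{-4}.$$

Fix this $m$ and put $Z=Z_m$, $Y=XGZ$. Since $GZ$ is distributed as $Z_{m+{\bf1}}$, the conditional
mutual information of $X$ and $G$ given $Y$ satisfies
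$$I(X;G\mid Y)=H(X\mid Y)-H(X\mid XZ,G)=\Phi(m+{\bf1})-\Phi(m)\ll L^{-4}.$$
Let $U$ be uniform on $(0,1)$ and independent of $(X,G,Z)$, and let $X'$ be a function of $(Y,U)$
which has, given $Y$, the same conditional distribution as $X$. The relative entropy of the
distribution of $(X,G,Y)$ with respect to that of $(X',G,Y)$ is $I(X;G\mid Y)$. By Pinsker's
inequality, these distributions have total variation distance $O(L^{-2})$. As $Y/X=GZ$, we can take
$W=Y/X'$.

\bigskip\noindent
{\bf Proof of Theorem 1.} We take the negative assertion first. Its main point is that for each large
$N$ there is a set $A$ with
\begin{equation}\label{upper}
|A|=N,\qquad V(A)\ll Nw(N)L^2.
\end{equation}
Put $\beta=L^{-1/2}$, $J_0=\lfloor L-\log L\rfloor-1$ and $r_i=\lfloor e^i/L\rfloor$ for
$0\le i\le J_0$. All primes in $\cP_0,\dots,\cP_{J_0}$ exceed $e^L$, so (\ref{mert}) gives
$|\cP_i|\ge e^L/2\ge r_i$. Let $M$ be the product of all these primes, and let $\cF$ be the nonempty
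set of divisors of $M$ having exactly $r_i$ prime factors in $\cP_i$ for each $i$. For $d\in\cF$ we
have $\log d\le(J_0+1)e^L/L\le\log N$. Put $T=1+\log N$. By the pigeonhole principle there is an
integer $s$ such that the set $\cD=\cF\cap[e^s,e^{s+1})$ satisfies
\begin{equation}\label{pig}
\sum_{d\in\cF}\frac1d\le T\sum_{d\in\cD}\frac1d.
\end{equation}
Let $A_0=\{M/d:d\in\cD\}$, so that $1\le|A_0|\le N$. Let $c$ be uniform on $\{1,\dots,M\}$, and let
$\tau$ and $\tau_0$ count the divisors of $c$ in $\cF$ and in $\cD$, respectively. Taking $r=c/M$ in
(\ref{V}), we get
\begin{equation}\label{VA0}
V(A_0)=\EE\max\{d\in\cD:d\mid c\}\le e^{s+1}\PP(\tau_0\ge1).
\end{equation}
If $\tau_0\ge1$, then, according as $\tau\le T$ or $\tau>T$, one of the numbers
$\tau_0(T/\tau)^\beta$ and $(\tau/T)^{1-\beta}$ is at least $1$. Put
$\Delta=\max_{d\in\cF}\EE(\tau^{-\beta}\mid d\text{ divides }c)$. Writing $\tau_0$ and $\tau$ as sums
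of indicators and using (\ref{pig}), we find
\begin{equation}\label{split}
\PP(\tau_0\ge1)\le T^\beta\Delta\sum_{d\in\cD}\frac1d+T^{\beta-1}\Delta\sum_{d\in\cF}\frac1d
\le2T^\beta\Delta e^{-s}|A_0|.
\end{equation}

To estimate $\Delta$, fix $d\in\cF$ and condition on $d\mid c$. The primes $p\mid M/d$ divide $c$
independently, with probabilities $1/p$. If $K_i$ of them in $\cP_i$ do so, then
$$\tau=\prod_i\binom{r_i+K_i}{K_i}\ge\prod_i\frac{(r_i+1)^{K_i}}{K_i!}.$$
The $K_i$ are independent, and with $\mu_i'=\sum_{p\in\cP_i}1/(p-1)$ we have
$$\PP(K_i=j)\le\frac{(\mu_i')^j}{j!}\prod_{p\in\cP_i,\ p\nmid d}\Big(1-\frac1p\Big).$$
Since $d\le N$, we have $\sum_{p\mid d}1/p\ll e^{-L}\log N=1$. By (\ref{mert}) it follows that
$\prod_{p\mid M/d}(1-1/p)\ll e^{-J_0}\ll Le^{-L}$. Therefore
$$\Delta\ll Le^{-L}\prod_{i=0}^{J_0}\sum_{j\ge0}\frac{x_i^j}{(j!)^{1-\beta}},\qquad
x_i=\mu_i'(r_i+1)^{-\beta}\le2.$$
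From $(j!)^\beta-1\le\beta(j!)^\beta\log j!$ and $\beta\le1/2$ we see that the inner sum is at most
$$e^{x_i}+\beta\sum_{j\ge2}\frac{x_i^j\log j!}{\sqrt{j!}}\le\exp\big((1+O(\beta))x_i\big).$$
As $\sum_i|\mu_i'-1|=O(1)$ by (\ref{mert}), we also have
$$\sum_ix_i\le\sum_{i\ge0}\min\{1,(Le^{-i})^\beta\}+O(1)\le\log L+\beta^{-1}+O(1).$$
Thus $\Delta\ll L^2e^{\sqrt L-L}$. Since $T^\beta\ll e^{\sqrt L}$, relations (\ref{VA0}) and
(\ref{split}) yield $V(A_0)\ll|A_0|w(N)L^2$. The union of $\lceil N/|A_0|\rceil$ disjoint dilates of
$A_0$ has between $N$ and $2N$ elements. Any $N$ of them form a set satisfying (\ref{upper}), because
$V$ is monotone, subadditive and dilation invariant.

For $j\ge0$ choose a set $B_j$ of $2^j$ positive integers, satisfying (\ref{upper}) with $N=2^j$ when
$j$ is large. After dilating these sets we may assume $\max B_j<\min B_{j+1}$. Let $(n_k)$ be the
increasing enumeration of their union, so that $B_j=\{n_k:2^j\le k<2^{j+1}\}$. By (\ref{meas}), the
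set of $x\in[0,1]$ for which (\ref{main}) holds for some $k$ in this range has measure at most
$$2\psi(2^j)V(B_j)\ll\sum_{2^{j-1}<k\le2^j}\psi(k)w(k)(\log\log k)^2$$
for large $j$. Under (\ref{conv}) these measures are summable, and the Borel--Cantelli lemma gives the
negative assertion.

\medskip
For the positive assertion we show that {\it every} set $A$ of $N$ positive integers satisfies
\begin{equation}\label{lower}
V(A)\gg Nw(N)L^{-9}.
\end{equation}
We keep the notation (\ref{par}) and put
$$\ell=\lfloor L-8\sqrt L\log L\rfloor,\qquad t=\lfloor\sqrt\ell\rfloor.$$
Let $\cT$ be the set of products $g=p_1\cdots p_t$ of $t$ distinct primes from $\cP$ with
$i(p_1)+\dots+i(p_t)=\ell$.

We first estimate $\sum_{g\in\cT}1/g$. For fixed $i_1,\dots,i_t\in\{0,\dots,J\}$, the sum of
$1/(p_1\cdots p_t)$ over $p_j\in\cP_{i_j}$ is $1+o(1)$ by (\ref{mert}). The terms with a repeated
prime contribute $O(t^2/\min\cP)=o(1)$. The equation $i_1+\dots+i_t=\ell$ has $\binom{\ell+t-1}{t-1}$
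solutions in nonnegative integers, and the proportion of them with $\max i_j>J$ is at most
$$t\Big(1-\frac J{\ell+t}\Big)^{t-1}\le tL^{-1+o(1)}=o(1).$$
By Stirling's formula and $\ell\ge t^2$ we conclude that
\begin{equation}\label{mass}
\sum_{g\in\cT}\frac1g\gg\frac1{t!}\binom{\ell+t-1}{t-1}\ge\frac t\ell\cdot\frac{\ell^t}{(t!)^2}
\gg\frac{e^{2\sqrt\ell}}L.
\end{equation}

Let $G$ be a Poisson integer with parameters $\theta_p=p^{-1}e^{-i(p)/\sqrt\ell}$, $p\in\cP$. By
(\ref{mert}) we have $\Theta:=\sum_p\theta_p\le\sqrt\ell+O(1)$. Moreover
\begin{equation}\label{law}
\PP(G=g)=e^{-\Theta-\sqrt\ell}/g\qquad(g\in\cT),
\end{equation}
and so (\ref{mass}) gives
\begin{equation}\label{prob}
\PP(G\in\cT)\gg1/L.
\end{equation}
Let $X$ be independent of $G$ and uniformly distributed on $\{1/a:a\in A\}$, and take $Z,U,W$ from
Lemma 3.

For a positive rational $y$ and an integer $s$, define $D(y,s)=g$ if $g$ is the only element of $\cT$
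such that $y/g$ is an integer and $\lfloor\log g\rfloor=s$. If there is no such element, or more than
one, put $D(y,s)=0$. We claim that, uniformly for $g\in\cT$,
\begin{equation}\label{decode}
\PP\big(D(gZ,\lfloor\log g\rfloor)\ne g\big)=o(1).
\end{equation}
If the event in (\ref{decode}) occurs, then $gZ$ has a divisor $g'\in\cT$ with $g'\ne g$ and
$|\log(g'/g)|<1$. Write $g'/g=d'/d$ in lowest terms. As $g$ and $g'$ are squarefree and have the same
number of prime factors, we have $d\mid g$, $d'\mid Z$ and $d'>1$. For any $d'$ dividing an element of
$\cT$, the definition of $\cT$ and $1\le R_i\le2e^iL^5$ give
$$\PP(d'\mid Z)\le\prod_{p\mid d'}\frac{R_{i(p)}}p\le\frac{e^\ell(2L^5)^t}{d'}.$$
There are $2^t$ choices of $d$. Fix one and write $d'=pd''$ with $p\in\cP$. For given $d''$, the
number $\log p$ is confined to an interval of length $2$, so by Mertens' formula the sum of $1/p$ over
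the possible $p$ is $O(e^{J-L})$. The sum of $1/d''$ is at most $\prod_{p\in\cP}(1+1/p)\ll e^J$. Hence
the probability in (\ref{decode}) is
$$\ll(4L^5)^te^{\ell+2J-L}\le\exp\big(-\sqrt L\log L+O(\sqrt L)\big),$$
which proves the claim.

Lemma 3, (\ref{decode}) and (\ref{prob}) now show that
$$\PP\big(G\in\cT,\ D(W,\lfloor\log G\rfloor)=G\big)\ge(1-o(1))\PP(G\in\cT)-O(L^{-2})
\ge\tfrac12\PP(G\in\cT).$$
Since $(Z,U)$ is independent of $(X,G)$, we can fix a value of $(Z,U)$ for which the conditional
probability of the event on the left is still at least $\frac12\PP(G\in\cT)$. Then $W$ becomes a
function of $XG$ alone. Let $\cS$ be the set of pairs $(a,g)\in A\times\cT$ such that this event
occurs for $X=1/a$, $G=g$. By (\ref{law}),
\begin{equation}\label{S}
\sum_{(a,g)\in\cS}\frac1g\ge\frac N2\sum_{g\in\cT}\frac1g.
\end{equation}
For $(a,g)\in\cS$, the number $g$ is determined by $a/g$ and $\lfloor\log g\rfloor$. Thus the pairs in
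$\cS$ with a given quotient $a/g=h$ have distinct values of $\lfloor\log g\rfloor$, and in the
notation of Lemma 1 they contribute $O(1/g(h))$ to the left side of (\ref{S}). By Lemma 1, (\ref{S})
and (\ref{mass}),
$$V(A)\gg\frac N{\log N}\cdot\frac{e^{2\sqrt\ell}}L.$$
Since $2\sqrt\ell=2\sqrt L-8\log L+o(1)$, this is (\ref{lower}).

Finally, let $(n_k)$ be any increasing sequence and assume (\ref{div}). Put $\Psi(n_k)=\psi(k)$, and
$\Psi(n)=0$ for all other $n$. As $\psi(k)/n_k$ is non-increasing, the supremum in (\ref{catlin}) is
attained at the first $n_k$ divisible by $q$, if there is one. The sum in (\ref{catlin}) therefore
equals $\sum_k\psi(k)\nu_k$. The function $u(k)=w(k)(\log\log k)^{-9}$ is slowly varying, so
(\ref{lower}) gives
$$\sum_{k\le N}\nu_k\gg Nu(N)\gg\sum_{3\le k\le N}u(k)$$
for large $N$. The resulting inequality between the two sums also holds for bounded $N$, since
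$\nu_1=1$. By partial summation and (\ref{div}), $\sum_k\psi(k)\nu_k=\infty$. The theorem of
Koukoulopoulos and Maynard now shows that (\ref{main}) has infinitely many solutions for almost all
$x$.

\bigskip\noindent
{\bf Proof of Theorem 2.} For large $N$, relation (\ref{t2a}) is (\ref{lower}) with
$A=\{n_1,\dots,n_N\}$, and for bounded $N$ it follows from $\nu_1=1$. For the sequence constructed
above, subadditivity and (\ref{upper}) give
$$\sum_{k\le N}\nu_k\le\sum_{2^j\le N}V(B_j)\ll Nw(N)(\log\log N)^2,$$
which is (\ref{t2b}). By (\ref{meas}), the set of $x\in[0,1]$ with
$\min_{k\le N}\|n_kx\|\le(\log N)^{1-\e}/N$ then has measure
$$\ll(\log N)^{-\e}\exp(2\sqrt{\log\log N})(\log\log N)^2,$$
and this tends to $0$. Hence the set of $x$ for which this inequality holds for all large $N$ is null,
and (\ref{t2c}) follows.

\begin{thebibliography}{99}

\bibitem{abs} C. Aistleitner, I. Berkes and K. Seip, GCD sums from Poisson integrals and systems of
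dilated functions. J. Eur. Math. Soc. 17 (2015), 1517--1546.

\bibitem{aem} C. Aistleitner, D. El-Baz and M. Munsch, Difference sets and the metric theory of small
gaps. Int. Math. Res. Not. (2023), 3848--3884.

\bibitem{bec} W. Beckner, Inequalities in Fourier analysis. Ann. of Math. 102 (1975), 159--182.

\bibitem{be} I. Berkes, On convergence and growth of sums $\sum c_kf(kx)$. arXiv preprint, November
2012.

\bibitem{bs} A. Bondarenko and K. Seip, GCD sums and complete sets of square-free numbers. Bull.
London Math. Soc. 47 (2015), 29--41.

\bibitem{bt} R. de la Bret\`eche and G. Tenenbaum, Sommes de G\'al et applications. Proc. London Math.
Soc. 119 (2019), 104--134.

\bibitem{ca} J. W. S. Cassels, Some metrical theorems in Diophantine approximation I. Proc. Cambridge
Philos. Soc. 46 (1950), 209--218.

\bibitem{ct} T. M. Cover and J. A. Thomas, Elements of Information Theory, 2nd ed. Wiley, 2006.

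\bibitem{ds} R. J. Duffin and A. C. Schaeffer, Khintchine's problem in metric Diophantine
approximation. Duke Math. J. 8 (1941), 243--255.

\bibitem{dh} T. Dyer and G. Harman, Sums involving common divisors. J. London Math. Soc. 34 (1986),
1--11.

\bibitem{fo} K. Ford, The distribution of integers with a divisor in a given interval. Ann. of Math.
168 (2008), 367--433.

\bibitem{gw} B. Green and A. Walker, Extremal problems for GCDs. Combin. Probab. Comput. 30 (2021),
922--929.

\bibitem{ha} G. Harman, Metric Number Theory. Oxford University Press, 1998.

\bibitem{hm} M. Hauke-Treuer and M. Munsch, Diophantine approximation with restricted denominators,
metric gaps, and GCD sums of rough numbers. arXiv:2611.41149 (2026).

\bibitem{kv} V. A. Kaimanovich and A. M. Vershik, Random walks on discrete groups: boundary and
entropy. Ann. Probab. 11 (1983), 457--490.

\bibitem{km} D. Koukoulopoulos and J. Maynard, On the Duffin--Schaeffer conjecture. Ann. of Math. 192
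(2020), 251--307.

\bibitem{ta} T. Tao, The logarithmically averaged Chowla and Elliott conjectures for two-point
correlations. Forum Math. Pi 4 (2016), e8.

\end{thebibliography}

\end{document}
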